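\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sys}{\operatorname{sys}}

\title[Entropy across Markov spectra of translation surfaces]
{On the continuity of entropy across the Markov spectra of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be an $SL(2,\R)$-orbit closure of translation surfaces, of rank $r$ and with $s$ rel directions. Let $h_{\M}(t)$ be the topological entropy of the Teichm\"uller flow on the set of surfaces of $\M$ with Markov value at most $t$, that is, on the orbits along which no saddle connection gets shorter than $\sqrt{2/t}$. We show that $h_{\M}$ is continuous at every $t$ with $h_{\M}(t)>r-1+s$. For the modular surface this is the continuity statement in Moreira's theorem on the classical spectra. For the minimal strata of abelian differentials and the principal strata of quadratic differentials it covers more than the upper half of the possible values of the entropy. In the same range, $h_{\M}(t)$ is the growth rate of the number of closed Teichm\"uller geodesics with Markov value less than $t$.
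\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Classical spectra}
The Lagrange spectrum $\mathcal L$ is the set of finite values of
$$\ell(\alpha)=\limsup_{q\to\infty}\frac{1}{q\,\operatorname{dist}(q\alpha,\Z)},\qquad \alpha\in\R\setminus\mathbb Q.$$
It is discrete below $3$ and contains a half-line. The passage from one regime to the other is described by a theorem of Moreira \cite{Mo}. Writing $HD$ for Hausdorff dimension, he proved that
\begin{itemize}
\item the function $D(t)=HD(\{\alpha:\ell(\alpha)\le t\})$ is continuous;
\item $HD(\mathcal L\cap(-\infty,t))=\min\{1,2D(t)\}$, and the same holds for the Markov spectrum.
\end{itemize}

The first item is a statement about a flow. Let $g_\tau=\operatorname{diag}(e^\tau,e^{-\tau})$ act on the space of flat tori of area one, and let $\sys(X)$ be the length of a shortest closed geodesic of $X$. The Markov spectrum is the set of finite values of $\sup_{\tau}2/\sys(g_\tau X)^2$. The tori for which this supremum is at most $t$ form a compact invariant set, and the topological entropy of the flow on this set is $2D(t)$. So this entropy depends continuously on $t$. The purpose of this paper is to extend this fact to surfaces of higher genus.

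\subsection{Spectra of translation surfaces}
The group $SL(2,\R)$ acts on each stratum of translation surfaces of area one, and $g_\tau$ acts as the Teichm\"uller flow. Let $\M$ be the closure of an $SL(2,\R)$-orbit, for instance a connected component of a stratum. Now $\sys(X)$ denotes the length of a shortest saddle connection of $X$. Put
$$f(X)=\frac{2}{\sys(X)^2},\qquad m(X)=\sup_{\tau\in\R}f(g_\tau X),\qquad \ell(X)=\limsup_{\tau\to\infty}f(g_\tau X).$$
We call $m(X)$ the \emph{Markov value} of $X$. The finite values of $m$ and of $\ell$ form the Markov and Lagrange spectra of $\M$. The Lagrange spectra were introduced by Hubert, Marchese and Ulcigrai \cite{HMU}, who extended to them several properties of $\mathcal L$. See \cite{AMU} for Hall rays, \cite{BD} for the bottom of the spectrum, and \cite{MTW} for bounds on the dimension of the set of bounded directions on a given surface.

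For $t>0$ the set
$$\M_t=\{X\in\M:m(X)\le t\}$$
is compact and invariant. It is the union of the Teichm\"uller geodesics that stay in the $\sqrt{2/t}$-thick part of $\M$. We study the non-decreasing function
$$h_{\M}(t)=h_{\rm top}(g_1|_{\M_t}),$$
with the convention that the empty set has entropy $0$. It is the counterpart of $2D(t)$. Its behavior at infinity is known for strata: it tends to the entropy of the Masur--Veech measure (see \cite{BG,H1,H2}, and \cite{EMR} for related counting results). To our knowledge, its continuity was not known for any stratum of genus at least two.

The continuity results of Urba\'nski \cite{Ur} for circle maps, of Moreira \cite{Mo}, and of Cerqueira, Matheus and Moreira \cite{CMM} for generic functions on surface horseshoes, all concern systems with one unstable direction. The arguments of \cite{Mo,CMM} use the order on the unstable Cantor set: most words lie between two other admissible words, and this keeps them strictly below the level $t$. In higher genus there is no such order. Moreover $f$ is fixed, so we cannot appeal to genericity, and the holonomy of a given saddle connection is constant along many unstable directions.

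\subsection{Statement of the main theorem}
Two integers are attached to $\M$: its rank $r\geq1$ and the number $s\geq 0$ of its rel directions (see Subsection \ref{ss.period}). A stratum of genus $g$ with $\sigma$ singularities has $r=g$ and $s=\sigma-1$, and its Masur--Veech measure has entropy $2r+s$.

\begin{theorem}\label{main}
Let $\M$ be an orbit closure of rank $r$ with $s$ rel directions. Then $h_{\M}$ is right continuous, and it is continuous at every $t$ such that
$$h_{\M}(t)>r-1+s.$$
In particular, $t\mapsto\max\{h_{\M}(t),\,r-1+s\}$ is continuous on $(0,\infty)$.
\end{theorem}

When $r=1$ and $s=0$, as for flat tori, the theorem gives continuity everywhere. Components of strata of quadratic differentials become orbit closures through the orientation double cover, and the principal stratum in genus $g$ has $r=3g-3$ and $s=0$. So we have the following special cases.

\begin{corollary}
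For a component $\M$ of the minimal stratum $\mathcal H(2g-2)$, whose entropy is $2g$, the function $h_{\M}$ is continuous wherever it exceeds $g-1$. For the principal stratum of quadratic differentials in genus $g\ge2$, whose entropy is $6g-6$, it is continuous wherever it exceeds $3g-4$.
\end{corollary}

The proof also counts pseudo-Anosov orbits in the thick part.

\begin{corollary}\label{count}
Let $N_t(R)$ be the number of closed Teichm\"uller geodesics in $\M$ with length at most $R$ and Markov value less than $t$. If $h_{\M}(t)>r-1+s$, then
$$\lim_{R\to\infty}\frac{\log N_t(R)}{R}=h_{\M}(t).$$
In this range the growth rate is therefore a continuous function of $t$.
\end{corollary}

Our result falls short of a full analogue of Moreira's theorem in two ways. We do not know whether, for a stratum, $h_{\M}$ can jump where it is at most $r-1+s$. Also, we prove nothing about the Hausdorff dimension of the spectra themselves.

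The general plan, which is to find a horseshoe strictly below the level $t$ that carries almost all the entropy, is that of \cite{Mo,CMM}. We build the horseshoe from an invariant measure, as Katok \cite{Ka} does. Linear subspaces attached to conditional measures appear in the work of Katok and Spatzier \cite{KS}, and Lemma \ref{ruelle} is an inequality of the type found in \cite{LY}. The main new step is Proposition \ref{slow}, which uses the stable and the unstable directions together.

\section{Preliminary results}

\subsection{Period coordinates and hyperbolicity}\label{ss.period}
Let $S$ be the underlying surface and $\Sigma\neq\emptyset$ the set of singularities and marked points. Locally, a translation surface is determined by the classes $x,y\in H^1(S,\Sigma;\R)$ of the real and imaginary parts of its $1$-form. Its area is $\omega(x,y)$, where $\omega$ is the intersection form pulled back by the projection $p:H^1(S,\Sigma;\R)\to H^1(S;\R)$.

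By Eskin, Mirzakhani and Mohammadi \cite{EMM}, $\M$ is a properly immersed connected orbifold, given in these coordinates by
$$\{(x,y)\in V\times V:\ \omega(x,y)=1\}$$
for a linear subspace $V\subset H^1(S,\Sigma;\R)$. By Avila, Eskin and M\"oller \cite{AEM}, $p(V)$ is symplectic. Hence the kernel of $\omega$ on $V$ is $N=V\cap\ker p$. By definition $2r=\dim p(V)$ and $s=\dim N$. For $v\in V$ we write $v^\perp=\{w\in V:\omega(v,w)=0\}$.

Finite-to-one factor maps preserve topological entropy. So we may label the points of $\Sigma$, add a level $3$ structure and separate the branches of the immersion, and thus assume that $\M$ is a connected manifold. Using parallel transport, we let all charts take values in the same $V\times V$. Between two charts the flow is then locally of the form
\begin{equation}\label{flow}
g_\tau(x,y)=(e^{\tau}Ax,\,e^{-\tau}Ay),
\end{equation}
where $A\in GL(V)$ preserves $\omega$ and is the identity on $N$. In particular $\det A=1$. We fix a Euclidean norm on $V$ and a Riemannian distance $d$ on $\M$.

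A saddle connection defines a linear form $\gamma$ on $V$, and its holonomy is $(\gamma(x),\gamma(y))$. Since $\inf_\tau(e^{2\tau}a^2+e^{-2\tau}b^2)=2|ab|$, we have
\begin{equation}\label{area}
m(X)=\sup_{\gamma}\frac{1}{|\gamma(x)\gamma(y)|},
\end{equation}
where $\gamma$ runs over the saddle connections of $X$. We use two standard facts. First, $f$ is proper and locally Lipschitz. Second, over a compact subset of a chart, the saddle connections of bounded length define finitely many linear forms.

At a point $(x,y)$ the tangent space of $\M$ splits invariantly as
$$E^u\oplus\R(x,-y)\oplus E^s,\qquad E^u=y^\perp\times\{0\},\quad E^s=\{0\}\times x^\perp.$$
Forni \cite{Fo} proved that, for every ergodic invariant probability measure, the exponents of the Kontsevich--Zorich cocycle on the symplectic orthogonal of $p(x)$ and $p(y)$ lie in $(-1,1)$. The exponents on $N$ vanish. So, for all such measures, the exponents of the flow are positive on $E^u$ and negative on $E^s$. These bundles are continuous, and it follows in the usual way that \emph{every compact invariant set $K\subset\M$ is uniformly hyperbolic}.

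We need two classical consequences of hyperbolicity; see \cite{Bo1,Bo2,FH}.
\begin{itemize}
\item[(U)] The map $g_1|_K$ is entropy-expansive, so entropy is upper semicontinuous on its invariant probability measures.
\item[(S)] There are $C_0,\lambda,\delta_0>0$ with the following property. Let $n\geq1$, $\delta\le\delta_0$, and let $X_i\in K$ satisfy $d(g_nX_i,X_{i+1})\le\delta$ for all $i\in\Z$. Then there are $Z\in\M$ and times $\tau_i$, with $\tau_0=0$ and $|\tau_{i+1}-\tau_i-n|\le C_0\delta$, such that
$$d(g_{\tau_i+u}Z,\,g_uX_i)\le C_0\,\delta\,e^{-\lambda\min\{u,\,n-u\}}\qquad(0\le u\le n+1).$$
If $(X_i)$ has period $k$, one can arrange that $g_{\tau_k}Z=Z$.
\end{itemize}

\subsection{Stable and unstable spans}\label{ss.coding}
From now on we fix $t$ with $K=\M_t\ne\emptyset$. We write $T=g_1$ and fix an ergodic $T$-invariant probability measure $\mu$ on $K$.

Take finitely many charts covering $K$. Let $\cP$ be a finite partition of $K$ into sets of small diameter with $\mu$-null boundaries. To each element of $\cP$ we assign a chart containing a neighborhood of it of fixed size. This gives coordinates $x(X),y(X)$ for $X\in K$. Their norms are bounded above and below, and $\hat x(X),\hat y(X)$ denote the corresponding unit vectors. Let $\theta_i(X)$ be the element of $\cP$ that contains $T^iX$, and put
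$$h_0=h_\mu(T,\cP).$$

If $\cP$ is fine enough, the matrix $A(X)$ that describes $T$ in \eqref{flow} depends only on $\theta_0(X)$ and $\theta_1(X)$, and \eqref{flow} holds with this matrix on a ball of fixed radius around $X$. Let $A_n(X)$ be the cocycle it generates. By hyperbolicity, after decreasing $\lambda$ if necessary, for $n\geq0$ we have
\begin{equation}\label{hyp}
\begin{aligned}
|e^{n}A_n(X)v|&\geq C^{-1}e^{\lambda n}|v|&&\text{if }v\in y(X)^\perp,\\
|e^{-n}A_n(X)v|&\le Ce^{-\lambda n}|v|&&\text{if }v\in x(X)^\perp.
\end{aligned}
\end{equation}
Here and below $C$ is a constant that may change from line to line. As $V=\R x\oplus y^\perp=\R y\oplus x^\perp$, we also get
\begin{equation}\label{norm}
\|A_n(X)^{\pm1}\|\le Ce^{n}.
\end{equation}

\begin{lemma}\label{holder}
If $\theta_i(X)=\theta_i(X')$ for $0\le i\le n$, then $|\hat x(X)\pm\hat x(X')|\le Ce^{-\lambda n}$ for one choice of sign. If the symbols agree for $-n\le i\le0$, the same holds for $\hat y$.
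\end{lemma}

\begin{proof}
Write $x(X')=\alpha x(X)+v$ with $v\in y(X)^\perp$. The number $\alpha=\omega(x(X'),y(X))$ is bounded. Since $A_n(X)=A_n(X')$, the vector $e^nA_n(X)v=x(T^nX')-\alpha x(T^nX)$ is bounded. So $|v|\le Ce^{-\lambda n}$ by \eqref{hyp}. The second statement is symmetric.
\end{proof}

Thus the line $\R x$ is determined by the future $(\theta_i)_{i\geq0}$, and the line $\R y$ by the past $(\theta_i)_{i\le0}$. Let $\mu^u_X$ be the conditional measure of $\mu$ given the past of $X$, and $\mu^s_X$ the conditional measure given its future.

\begin{definition}
The \emph{unstable span} $F^u(X)$ is the smallest subspace of $V$ containing $x(X')$ for $\mu^u_X$-almost every $X'$. The \emph{stable span} $F^s(X)$ is the smallest subspace containing $y(X')$ for $\mu^s_X$-almost every $X'$.
\end{definition}

The subspace $F^u$ is a measurable function of the past, and $F^s$ of the future. Almost surely $x\in F^u$ and $y\in F^s$. The past of $TX$ determines both $A(X)$ and the past of $X$, so $F^u(TX)\subset A(X)F^u(X)$. By ergodicity $\dim F^u$ is constant, and the inclusion is an equality. The same argument applies to $F^s$ and $T^{-1}$. Hence, almost surely,
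\begin{equation}\label{equiv}
F^u(TX)=A(X)F^u(X),\qquad F^s(TX)=A(X)F^s(X).
\end{equation}

For any measurable family of subspaces $W$ that is invariant in this sense, put
$$\chi(W)=\int\log\left|\det\left(A(X)|_{W(X)}\right)\right|\,d\mu(X).$$
For example $\chi(\R x)=-1$, $\chi(\R y)=1$ and $\chi(V)=0$. Also $\chi(W)=0$ when $W\subset N$.

\subsection{Typical sequences of sets}
The following terminology shortens several Borel--Cantelli arguments.

\begin{definition}
A sequence $(R_j)_{j\geq1}$ of measurable subsets of $K$ is \emph{typical} if, for $\mu$-almost every $X$, one has $T^nX\in R_{|n|}$ for all but finitely many $n\in\Z$.
\end{definition}

\begin{lemma}\label{typical}
A finite intersection of typical sequences is typical. Moreover, for all $c,\eta>0$:
\begin{enumerate}
\item If $(R_j)$ is typical and $\sum_j\mu(R_j\setminus R_j')<\infty$, then $(R'_j)$ is typical.
\item If $\varphi\in L^1(\mu)$ and $J=\lceil cj\rceil$, the sets where $\frac1J\sum_{i=0}^{J-1}\varphi\circ T^{i}$ is within $\eta$ of $\int\varphi\,d\mu$ form a typical sequence. The same holds with $T^{-1}$ in place of $T$.
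\item If $\psi$ is measurable and $\psi\circ T-\psi$ is bounded, then $\int(\psi\circ T-\psi)\,d\mu=0$, and the sets $\{|\psi|\le\eta j\}$ form a typical sequence.
\end{enumerate}
\end{lemma}

\begin{proof}
The first assertion is clear, and (1) is the Borel--Cantelli lemma. In (2), with $j=|n|$, the sum at $T^nX$ is a sum or a difference of two Birkhoff sums at $X$ of length $O(|n|)$, so the ergodic theorem applies. In (3), $\psi(T^nX)/n$ tends to the integral as $n\to\pm\infty$, and the limit is $0$ by recurrence.
\end{proof}

\section{Proof of Theorem \ref{main}}

By \eqref{area}, an orbit of $K$ reaches the level $t$ at a saddle connection $\gamma$ exactly when $B(x,y)=0$ for one of the two bilinear forms
$$B(v,w)=\gamma(v)\gamma(w)\pm\omega(v,w)/t.$$
Here $x$ is essentially a function of the future and $y$ a function of the past. We want to show that $B(x,y)$ does not become exponentially small along typical orbits, since shadowing then produces a horseshoe below the level $t$.

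The conditional measures do not concentrate near hyperplanes of their spans. So if $B(x,y)$ is very small, then $B(x,\cdot)$ is typically small on all of $F^s$. The stable span depends on the future, which prevents us from repeating the argument directly in the other variable. We show, however, that $F^s$ takes very few values at exponential precision, and a union bound then shows that $B$ is small on all of $F^u\times F^s$. As $\gamma(v)\gamma(w)$ has rank one, this forces the two spans to be almost orthogonal for $\omega$. We begin by checking that such orthogonality is incompatible with large entropy.

\subsection{The isotropic case}

\begin{lemma}\label{ruelle}
One has $h_0\le\dim F^u+\chi(F^u)$ and $h_0\le\dim F^s-\chi(F^s)$.
\end{lemma}

\begin{proof}
We prove the first inequality. The second one is the same statement for $T^{-1}$. Put $k=\dim F^u$ and fix $\eta>0$. Let $\mathcal U$ be the set of points of $K$ within distance $\epsilon$ of a point in another element of $\cP$. Since the boundaries are null, we can choose $\epsilon>0$ with $\mu(\mathcal U)<\eta$. Consider the points $X$ such that
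\begin{itemize}
\item the cylinder given by $\theta_1(X)\dots\theta_n(X)$ has $\mu^u_X$-measure at most $e^{-(h_0-\eta)n}$,
\item $|\det(A_n(X)|_{F^u(X)})|\le e^{(\chi(F^u)+\eta)n}$,
\item $T^iX\in\mathcal U$ for at most $\eta n$ indices $1\le i\le n$.
\end{itemize}
These are three conditions on Birkhoff sums, and their probability tends to $1$. So for large $n$ there is a set $Y$ of such points, all with the same past, whose conditional measure is at least $1/2$. On $Y$ the chart, the line $\R y$ and the subspace $F=F^u$ are constant, and we may assume that $x\in F$.

For a small $\epsilon'>0$ and $X\in Y$, consider the ellipsoid
$$Q_X=x(X)+\{v\in F:\ |e^nA_n(X)v|\le\epsilon'\}.$$
By \eqref{norm}, these vectors $v$ satisfy $|e^iA_i(X)v|\le C\epsilon'$ for $0\le i\le n$. In particular the ellipsoids lie in a ball of $F$ of bounded radius. Each has volume at least a constant times $e^{-(k+\chi(F^u)+\eta)n}$. So a maximal disjoint family of them has at most $Ce^{(k+\chi(F^u)+\eta)n}$ members, with $C$ independent of $n$.

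Let $X'\in Y$. Then $Q_{X'}$ meets a member $Q_X$ of the family at some vector $x''$. Let $X''\in\M$ have coordinates $(x'',\,y/\omega(x'',y))$. This point does not depend on the choice of $y$ in the line $\R y$. By \eqref{flow} and induction on $i$, the point $T^iX''$ is within $C\epsilon'$ of both $T^iX$ and $T^iX'$ for $0\le i\le n$. If $\epsilon'$ is small, it follows that $\theta_i(X')=\theta_i(X)$ unless $T^iX\in\mathcal U$. Counting the cylinders that meet $Y$, we obtain
$$\frac12\le Ce^{(k+\chi(F^u)+\eta)n}\,|\cP|^{\eta n}\,e^{-(h_0-\eta)n}.$$
Let $n\to\infty$ and then $\eta\to0$.
\end{proof}

Since $\omega(x,y)=1$, the restriction of $\omega$ to $F^u\times F^s$ has rank at least one.

\begin{definition}
We say that $(\mu,\cP)$ is \emph{isotropic} if, almost surely, $y\notin F^u$, $x\notin F^s$, and the restriction of $\omega$ to $F^u\times F^s$ has rank one.
\end{definition}

By \eqref{equiv} and ergodicity, each of these three conditions has probability $0$ or $1$.

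\begin{proposition}\label{isotropic}
If $(\mu,\cP)$ is isotropic, then $h_0\le r-1+s$.
\end{proposition}

\begin{proof}
Put $V_0=x^\perp\cap y^\perp$. It has dimension $2r-2+s$, the kernel of $\omega$ on it is $N$, and $\chi(V_0)=0$. Write
$$F^u=\R x\oplus E,\qquad F^s=\R y\oplus E',$$
where $E=F^u\cap y^\perp$ and $E'=F^s\cap x^\perp$ are invariant families.

We claim that $E\subset V_0$. Otherwise, on a set of positive measure, $E$ contains a vector $y+v$ with $v\in V_0$. By \eqref{hyp}, $e^{-n}A_n(X)(y+v)-y(T^nX)\to0$. So the distance from $\hat y$ to $F^u$ tends to $0$ along the orbit. By recurrence this distance vanishes on a set of positive measure, which is excluded. In the same way $E'\subset V_0$.

The restriction of $\omega$ to $F^u\times F^s$ is therefore block diagonal, and the rank condition gives $\omega(E,E')=0$. That is, $E'$ is contained in the orthogonal $E^\circ$ of $E$ in $V_0$. By \eqref{norm}, $\chi(E^\circ)-\chi(E')\le\dim E^\circ-\dim E'$. So Lemma \ref{ruelle} gives
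\begin{equation}\label{two}
h_0\le\dim E+\chi(E),\qquad h_0\le\dim E'-\chi(E')\le\dim E^\circ-\chi(E^\circ).
\end{equation}

The form $\omega$ induces an invariant perfect pairing between $E/(E\cap N)$ and $V_0/E^\circ$. Apply Lemma \ref{typical}(3) to the logarithm of the absolute value of its determinant in orthonormal bases. This gives
$$\chi(E)-\chi(E\cap N)+\chi(V_0)-\chi(E^\circ)=0,$$
that is, $\chi(E)=\chi(E^\circ)$. Adding the inequalities \eqref{two}, we get
$$2h_0\le\dim E+\dim E^\circ=\dim V_0+\dim(E\cap N)\le 2r-2+2s.\qedhere$$
\end{proof}

\subsection{A technical proposition}
The conditional measures are not carried by any hyperplane of their spans. We now iterate this fact along orbits to obtain an exponential estimate.

\begin{proposition}\label{noncon}
Given $\epsilon>0$, there are $\kappa>0$ and a typical sequence $(R_j)$ such that, for almost every $X$, every $j$ and every linear form $\xi$ on $V$,
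\begin{align*}
\mu^u_X\left\{X'\in R_j:\ |\xi(\hat x(X'))|<e^{-\epsilon j}\,\|\xi|_{F^u(X)}\|\right\}&\le e^{-\kappa j},\\
\mu^s_X\left\{X'\in R_j:\ |\xi(\hat y(X'))|<e^{-\epsilon j}\,\|\xi|_{F^s(X)}\|\right\}&\le e^{-\kappa j}.
\end{align*}
\end{proposition}

\begin{proof}
By symmetry it is enough to obtain the first inequality. We may assume that $\xi|_{F^u(X)}\neq0$. We may also assume that $j$ is large, by taking $R_j=\emptyset$ for small $j$.

For $\beta>0$, let $\Omega_\beta$ be the set of $X$ such that
$$\mu^u_X\left\{X':|\zeta(\hat x(X'))|<\beta\right\}\le1-\beta$$
for every linear form $\zeta$ of norm one on $F^u(X)$. This condition depends only on the past. Almost every $X$ satisfies it for all small $\beta$. Indeed, otherwise a limit of forms violating it would be a nonzero form on $F^u(X)$ that vanishes on $x(X')$ for $\mu^u_X$-almost every $X'$. Fix $\beta$ with $\mu(\Omega_\beta)>1/2$.

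Let $\mathcal F_i$ be the $\sigma$-algebra generated by the symbols $\theta_a$, $a\le i$. For $X'$ with the same past as $X$ and $i\geq0$, put
$$\xi_i=\xi\circ A_i(X')^{-1},\qquad \rho_i(X')=\frac{|\xi_i(\hat x(T^iX'))|}{\|\xi_i|_{F^u(T^iX')}\|}.$$
By \eqref{equiv} the denominator is nonzero, and $\rho_i\le e^{bi}\rho_0$ for a constant $b>0$ that depends only on the matrices $A$. Both $\xi_i$ and $F^u\circ T^i$ are $\mathcal F_i$-measurable. Hence
\begin{equation}\label{onestep}
\mu^u_X(\rho_i<\beta\mid\mathcal F_i)\le1-\beta\qquad\text{on }T^{-i}\Omega_\beta.
\end{equation}

By Lemma \ref{holder} there is an integer $L\geq1$, independent of $\xi$ and $i$, such that $\rho_i$ varies by at most $\beta/4$ on each atom of $\mathcal F_{i+L}$. Let $D_i\in\mathcal F_{i+L}$ be the event that the conditional expectation of $\rho_i$ given $\mathcal F_{i+L}$ is at most $\beta/2$. Then
$$\{\rho_i\le\beta/4\}\subset D_i\subset\{\rho_i<\beta\}.$$
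Let $i_1$ be the first time $i\geq0$ with $T^iX'\in\Omega_\beta$, and let $i_{q+1}$ be the first such time $i\geq i_q+L$. These are stopping times, and $D_{i_1},\dots,D_{i_q}$ are determined at time $i_{q+1}$. So \eqref{onestep} gives
\begin{equation}\label{product}
\mu^u_X(D_{i_1}\cap\dots\cap D_{i_q})\le(1-\beta)^q.
\end{equation}

Put $J=\lceil\epsilon j/(2b)\rceil$. Let $R_j$ be the set of points that visit $\Omega_\beta$ at no fewer than $J/2$ of the times $0\le i<J$. The sequence $(R_j)$ is typical by Lemma \ref{typical}(2). On $R_j$ we have $i_q<J$ for $q=\lceil J/(2L)\rceil$. If moreover $\rho_0<e^{-\epsilon j}$, then $\rho_i\le e^{-\epsilon j/2}\le\beta/4$ for all $i<J$, so the events $D_{i_1},\dots,D_{i_q}$ all occur. The result now follows from \eqref{product}.
\end{proof}

\subsection{The stable span takes few values}
On subspaces of $V$ of a given dimension we use the distance
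$$\operatorname{dist}(F,F')=\max\{\operatorname{dist}(v,F'):v\in F,\ |v|=1\}.$$
A typical future is compatible with a proportion $e^{-o(j)}$ of all the typical past words of length $j$. On the other hand, futures with different stable spans share almost none of these words. Comparing the two facts gives the next result.

\begin{proposition}\label{few}
Let $0<\epsilon<\lambda/5$ and $\eta>0$. There are a typical sequence $(R'_j)$ and sets $\mathcal Y_j$ of at most $e^{\eta j}$ subspaces such that, for each $X\in R'_j$, the span $F^s(X)$ is within $e^{-4\epsilon j}$ of a member of $\mathcal Y_j$.
\end{proposition}

\begin{proof}
Take $\kappa$ and $(R_j)$ from Proposition \ref{noncon}. We may assume that $\eta<\kappa$. Let $w_j(X)$ be the word $\theta_{-j}(X)\dots\theta_0(X)$. We first shrink the sets $R_j$, keeping the sequence typical, so that
\begin{itemize}
\item[(a)] $\mu^s_X\{w_j=w_j(X)\}\le e^{-(h_0-\eta/3)j}$ for $X\in R_j$;
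\item[(b)] $w_j$ takes at most $e^{(h_0+\eta/3)j}$ values on $R_j$.
\end{itemize}
Both follow from Lemma \ref{typical}(2). For (a), the quantity $-\log\mu^s_X\{w_j=w_j(X)\}$ is a Birkhoff sum, under $T^{-1}$, of an information function with integral $h_0$. For (b), let $\nu$ be a $k$-step Markov approximation of the process $(\theta_i)$, with $k$ so large that its entropy is less than $h_0+\eta/6$. Up to a bounded term, $-\log\nu(w_j(X))$ is a Birkhoff sum of a function whose integral is this entropy. So we can require $\nu(w_j(X))\geq e^{-(h_0+\eta/3)j}$ on $R_j$, which implies (b).

Now put
$$R'_j=\{X\in R_j:\mu^s_X(R_j)\geq j^{-2}\},$$
and remove from it the null set where the almost sure properties of the conditional measures fail. We have $\mu(R_j\setminus R'_j)\le j^{-2}$, so $(R'_j)$ is typical.

Let $j$ be large and $Q=\lfloor e^{\eta j}\rfloor+1$. Suppose that $X_1,\dots,X_Q\in R'_j$ have stable spans $F_1,\dots,F_Q$ at mutual distances greater than $e^{-4\epsilon j}$. Let $\mathcal W_a$ be the set of words $w$ with $\mu^s_{X_a}(R_j\cap\{w_j=w\})>0$. Each $w\in\mathcal W_a$ is the word of some point whose vector $y$ lies in $F_a$.

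For $a\neq b$, choose a linear form $\xi$ of norm one that vanishes on $F_b$ and satisfies $\|\xi|_{F_a}\|>e^{-4\epsilon j}$. If $w_j(X')\in\mathcal W_b$, then Lemma \ref{holder} and $\lambda>5\epsilon$ give
$$|\xi(\hat y(X'))|\le Ce^{-\lambda j}<e^{-\epsilon j}\|\xi|_{F_a}\|.$$
So $\mu^s_{X_a}(R_j\cap\{w_j\in\mathcal W_b\})\le e^{-\kappa j}$ by Proposition \ref{noncon}. Hence the words of $\mathcal W_a$ that belong to no other $\mathcal W_b$ have total $\mu^s_{X_a}$-measure at least
$$j^{-2}-Qe^{-\kappa j}\geq j^{-2}/2.$$
By (a), there are at least $\frac12j^{-2}e^{(h_0-\eta/3)j}$ such words. Summing over $a$, we find that $w_j$ takes at least $\frac12j^{-2}e^{(h_0+2\eta/3)j}$ values on $R_j$. This contradicts (b).

So, for large $j$, we can take for $\mathcal Y_j$ a maximal $e^{-4\epsilon j}$-separated subset of $\{F^s(X):X\in R'_j\}$. For small $j$ we replace $R'_j$ by the empty set.
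\end{proof}

\subsection{Typical orbits approach the level $t$ slowly}
For $X\in K$ define
$$\Delta(X)=t-\max_{0\le u\le1}f(g_uX)\geq0.$$

\begin{proposition}\label{slow}
If $(\mu,\cP)$ is not isotropic, then for $\mu$-almost every $X$
$$\inf_{n\in\Z}e^{\lambda|n|}\Delta(T^nX)>0.$$
\end{proposition}

\begin{proof}
It is enough to show that the sets $\{\Delta>e^{-\lambda j}\}$ form a typical sequence. Indeed, this controls all large $|n|$, and by recurrence it also implies that $\mu\{\Delta=0\}=0$.

Suppose that $\Delta(X)\le t/2$. Then $X$ has a saddle connection $\gamma$ whose squared length on $g_uX$ is $2/(t-\Delta(X))$ for some $u\in[0,1]$. Together with \eqref{area}, this gives
$$\frac1t\le|\gamma(x)\gamma(y)|\le\frac{1}{t-\Delta(X)}.$$
Since $\omega(x,y)=1$, we get $|B(\hat x,\hat y)|\le C\Delta(X)$ for one of the forms
$$B(v,w)=\gamma(v)\gamma(w)\pm\omega(v,w)/t.$$
The length of $\gamma$ on $X$ is bounded, so only finitely many forms $B$ occur. Fix one of them, and fix $0<\epsilon<\lambda/5$. It remains to show that the complements of the sets
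$$H_j=\{X\in K:\ |B(\hat x,\hat y)|\le e^{-5\epsilon j}\}$$
form a typical sequence. We do this by bounding the norm of $B$ on $F^u\times F^s$ from below and from above.

\smallskip
\emph{Lower bound.} For large $j$, the product $|\gamma(\hat x)\gamma(\hat y)|$ is bounded below on $H_j$, because $|\omega(\hat x,\hat y)|$ is. So each of its two factors is bounded below. Since $(\mu,\cP)$ is not isotropic, one of the following three cases holds almost surely.
\begin{itemize}
\item $y\in F^u$. Then $\|B|_{F^u\times F^s}\|\geq|B(\hat y,\hat y)|=\gamma(\hat y)^2$.
\item $x\in F^s$. Then $\|B|_{F^u\times F^s}\|\geq|B(\hat x,\hat x)|=\gamma(\hat x)^2$.
\item The second singular value $\sigma_2(X)$ of $\omega|_{F^u\times F^s}$ is positive. Since $\gamma(v)\gamma(w)$ has rank at most one, $\|B|_{F^u\times F^s}\|\geq\sigma_2(X)/t$.
\end{itemize}
In the last case $\log\sigma_2\circ T-\log\sigma_2$ is bounded, by \eqref{equiv} and the invariance of $\omega$, so Lemma \ref{typical}(3) applies. In all cases there is a typical sequence $(R''_j)$ such that
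\begin{equation}\label{lower}
\|B|_{F^u\times F^s}\|\geq e^{-\epsilon j}\qquad\text{on }H_j\cap R''_j.
\end{equation}

\emph{Upper bound.} Take $\kappa$ and $(R_j)$ from Proposition \ref{noncon}. Take $(R'_j)$ and $\mathcal Y_j$ from Proposition \ref{few} with $\eta=\kappa/2$. Choose an orthonormal basis in each member of $\mathcal Y_j$, and let $\mathcal V_j$ be the set of all these basis vectors. Let $G_j$ be the set of $X\in R_j\cap R'_j\cap R''_j$ such that
\begin{align}
\|B(\hat x,\cdot)|_{F^s}\|&\le e^{\epsilon j}|B(\hat x,\hat y)|,\label{stepA}\\
\|B(\cdot,w)|_{F^u}\|&\le e^{\epsilon j}|B(\hat x,w)|\qquad\text{for all }w\in\mathcal V_j.\label{stepB}
\end{align}
Up to sign, the form $B(\hat x,\cdot)$ depends only on the future. So the second inequality of Proposition \ref{noncon} shows that \eqref{stepA} fails on a subset of $R_j$ of measure at most $e^{-\kappa j}$. The first inequality, applied to each form $B(\cdot,w)$, shows that \eqref{stepB} fails on a subset of $R_j$ of measure at most
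$$|\mathcal V_j|\,e^{-\kappa j}\le(\dim V)\,e^{-\kappa j/2}.$$
Hence $(G_j)$ is typical by Lemma \ref{typical}(1).

Let $X\in H_j\cap G_j$, and choose $Y\in\mathcal Y_j$ within $e^{-4\epsilon j}$ of $F^s(X)$. By \eqref{stepA}, $\|B(\hat x,\cdot)|_{F^s}\|\le e^{-4\epsilon j}$. So $|B(\hat x,w)|\le Ce^{-4\epsilon j}$ for each basis vector $w$ of $Y$. By \eqref{stepB}, $\|B|_{F^u\times Y}\|\le Ce^{-3\epsilon j}$, and therefore
$$\|B|_{F^u\times F^s}\|\le Ce^{-3\epsilon j}.$$
For large $j$ this contradicts \eqref{lower}. Thus $H_j\cap G_j=\emptyset$ for large $j$, as required.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}
We start with right continuity. Let $t_i\downarrow t$. If some $\M_{t_i}$ is empty, there is nothing to prove. Otherwise choose invariant measures on $\M_{t_i}$ with entropy at least $h_{\M}(t_i)-1/i$. Any limit of them is supported on $\bigcap_i\M_{t_i}=\M_t$. By (U), applied to $\M_{t_1}$, its entropy is at least $\lim_ih_{\M}(t_i)$. So $h_{\M}$ is right continuous.

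Now suppose that $h_{\M}(t)>r-1+s$, and fix $a$ with $r-1+s<a<h_{\M}(t)$. By the variational principle there is an ergodic measure $\mu$ on $K=\M_t$ with $h_\mu(T)>a$. Choose the partition $\cP$ so fine that $h_0>r-1+s$. By Proposition \ref{isotropic}, $(\mu,\cP)$ is not isotropic, so Proposition \ref{slow} applies.

We combine it with the Brin--Katok formula \cite{BK}. Writing $B_n(X,\epsilon)$ for the Bowen balls of $T$, this formula says that almost surely
$$\lim_{\epsilon\to0}\,\liminf_{n\to\infty}-\frac1n\log\mu(B_n(X,\epsilon))=h_\mu(T).$$
We obtain $\beta,\epsilon_0>0$, an integer $n_0$ and a set $\Gamma$ of positive measure such that, for $X\in\Gamma$,
$$\Delta(T^iX)\geq\beta e^{-\lambda|i|}\quad(i\in\Z),\qquad \mu(B_n(X,\epsilon_0))\le e^{-an}\quad(n\geq n_0).$$
Let $\delta>0$ be small in terms of $\beta$, $\epsilon_0$ and $K$. After shrinking $\Gamma$, we may assume that its diameter is at most $\delta$.

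There are arbitrarily large $n$ with $\mu(\Gamma\cap T^{-n}\Gamma)\geq\mu(\Gamma)^2/2$. For such an $n$, let $\mathcal S$ be a maximal $(n,\epsilon_0)$-separated subset of $\Gamma\cap T^{-n}\Gamma$. Then
\begin{equation}\label{size}
|\mathcal S|\geq\tfrac12\,\mu(\Gamma)^2e^{an}.
\end{equation}
For $X\in\mathcal S$ both $X$ and $T^nX$ lie in $\Gamma$. Hence
$$f(g_uX)\le t-\beta e^{-\lambda}\,e^{-\lambda\min\{u,\,n-u\}}\qquad(0\le u\le n+1).$$

Property (S) applies to every sequence $(X_i)\in\mathcal S^{\Z}$ and gives a point $Z$ and times $\tau_i$. The function $f$ is Lipschitz near $K$. So, if $\delta$ is small enough (independently of $n$),
$$f(g_{\tau_i+u}Z)\le t-\tfrac12\beta e^{-\lambda}\,e^{-\lambda\min\{u,\,n-u\}}\qquad(0\le u\le n+1).$$
These time intervals cover $\R$. Therefore
$$Z\in\M_{t'},\qquad\text{where}\quad t'=t-\tfrac12\beta e^{-\lambda(n+1)}<t.$$

It remains to count these orbits. For each word $(X_0,\dots,X_{k-1})\in\mathcal S^k$, extend it periodically and take the periodic point $Z$ given by (S). The integer $\lfloor(\tau_i-in)/(C_0\delta)\rfloor$ changes by at most $1$ when $i$ increases by $1$. So at least $3^{-k}|\mathcal S|^k$ words give the same integers for all $0\le i<k$.

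Take two different words among these, with points $Z,Z'$ and times $\tau_i,\tau'_i$, and let $X_i\neq X'_i$. Then $|\tau_i-\tau_i'|\le C_0\delta$, and $d(g_uX_i,g_uX'_i)\geq\epsilon_0$ for some $0\le u<n$. For small $\delta$ this gives
$$d(g_{\tau_i+u}Z,\,g_{\tau_i+u}Z')\geq\epsilon_0/2.$$
Thus $\M_{t'}$ contains at least $3^{-k}|\mathcal S|^k$ points that are $\epsilon_0/2$-separated by the flow within time $k(n+1)$. It follows that
\begin{equation}\label{final}
h_{\M}(t')\geq\frac{\log|\mathcal S|-\log3}{n+1}.
\end{equation}
By \eqref{size}, letting $n\to\infty$ gives $\sup_{t'<t}h_{\M}(t')\geq a$. Since $a$ can be taken arbitrarily close to $h_{\M}(t)$, the function $h_{\M}$ is left continuous at $t$. This proves Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{count}]
The separated points constructed above lie on closed orbits of $\M_{t'}$ of length at most $k(n+1)$. For fixed $n$, each such orbit contains $O(k)$ of them. The cover introduced in Subsection \ref{ss.period} has bounded fibers over compact sets, so projecting these orbits changes their number by a bounded factor at most. Hence $\liminf_R\frac1R\log N_t(R)$ is at least the right side of \eqref{final}, and so at least $h_{\M}(t)$.

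The opposite inequality is the usual bound for the closed orbits of an expansive flow. We apply it on a finite Galois cover of the stratum that is a manifold, with a metric invariant under the deck group. Lift one period of each closed geodesic, and sort the lifts by their approximate length and by the deck transformation that closes them up. This gives $O(R)$ classes. Two lifts in the same class that stay close for one period stay close forever, so they lie on the same orbit. Hence each class is a separated set for time $R$, and $N_t(R)\le e^{(h_{\M}(t)+o(1))R}$.
\end{proof}

\end{document}
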